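# Thurston's theorem for transcendental meromorphic functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Thurston's topological characterization for all transcendental meromorphic functions with finitely many singular values, and more generally for all transcendental maps of finite type on open subsets of the sphere. A postsingularly finite topological model is realized holomorphically if and only if it has no multicurve obstruction. From the case of general domains we deduce the same characterization when singular orbits may be infinite and converge to attracting cycles.

## 1. Introduction

Thurston's theorem [DH1] decides when a postcritically finite branched cover is equivalent to a rational map. Hubbard, Schleicher and Shishikura [HSS] extended it to exponential maps, and their extension underlies the classification of postsingularly finite exponential maps by Laubner, Schleicher and Vicol [LSV]. We prove the theorem for all transcendental maps of finite type.

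### Definitions

A *finite type map* [Ep] is a holomorphic map $g:\Omega\to\hat{\mathbb C}$ on a nonempty open set $\Omega\subset\hat{\mathbb C}$ such that:

- $g$ is nonconstant on each component of $\Omega$;
- no isolated point of $\hat{\mathbb C}\setminus\Omega$ is a removable singularity or a pole;
- $g$ is a covering over the complement of a finite set.

The smallest such finite set is the singular set $S(g)$. **We always assume $\Omega\ne\hat{\mathbb C}$**, which excludes only rational maps. For $\Omega=\mathbb C$ we get the transcendental meromorphic functions with finitely many singular values.

A *model* is a map $f=g\circ\theta$, where $\theta$ is a homeomorphism of $\hat{\mathbb C}$. All homeomorphisms preserve orientation. By uniformization, the models with $\Omega=\mathbb C$ are exactly the topologically holomorphic maps from a punctured sphere to the sphere that have infinite degree, parabolic type and finitely many singular values.

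A *marked set* is a closed set $A\supset S(g)$ with $|A|\ge3$ and $f(A\cap\operatorname{dom}f)\subset A$. A *realization* of $(f,A)$ is a holomorphic map $\phi_0\circ f\circ\phi_1^{-1}$, where $\phi_0,\phi_1$ are homeomorphisms of $\hat{\mathbb C}$ isotopic rel $A$.

A Jordan curve in $\hat{\mathbb C}\setminus A$ is *essential* if each side contains at least two points of $A$. A *multicurve* is a finite family of disjoint, pairwise nonhomotopic essential curves. A *lift* of $\gamma$ is a component of $f^{-1}(\gamma)$ that is a closed curve. For a multicurve $\Gamma=\{\gamma_i\}$ put
$$(M_\Gamma)_{ij}=\sum_{\delta}\frac1{\deg(f:\delta\to\gamma_j)},$$
summed over the lifts $\delta$ of $\gamma_j$ homotopic to $\gamma_i$ in $\hat{\mathbb C}\setminus A$. The sum converges, by Grötzsch's inequality applied to the $g$-preimages of an annulus around $\gamma_j$.

We call $\Gamma$ an *obstruction* if $M_\Gamma$ has spectral radius at least $1$. A *Levy cycle* is a cyclically ordered multicurve in which each curve has a degree one lift homotopic to the next. It is an obstruction.

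### Results

**Theorem A.** *Let $f$ be a model with a finite marked set $A$. Then $(f,A)$ has a realization if and only if it has no obstruction. In that case the pullback map on Teichmüller space has a fixed point attracting every orbit. If $\hat{\mathbb C}\setminus\Omega$ is countable, in particular for meromorphic functions, the realization is unique up to Möbius conjugacy.*

**Theorem B.** *Let $f$ be a model with an infinite marked set $A$. Suppose that the accumulation points of $A$ form finitely many cycles, near which $f$ is holomorphic, and that these cycles are attracting or superattracting. The following are equivalent.*

1. *$(f,A)$ has no obstruction.*
2. *$(f,A)$ has a realization in which $\phi_0,\phi_1$ are conformal on a neighbourhood $O$ of these cycles and isotopic rel $A\cup O$.*

*If $\hat{\mathbb C}\setminus\Omega$ is countable, such a realization is unique up to Möbius conjugacy.*

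**Corollary C.** *In both theorems, "obstruction" can be replaced by "Levy cycle" if $g$ is meromorphic on $\mathbb C$ without critical points, or if $g$ is entire and $\theta(\infty)=\infty$. For general meromorphic $g$ this replacement makes Theorem A false.*

The first case of the corollary includes the tangent family and all transcendental functions with polynomial Schwarzian derivative.

### Previous work

After [HSS], Shemyakov [Sh] treated the functions $\int e^{p}$, with $p$ a polynomial, and their compositions. The strongest previous result is van Strien's recent theorem [vS], which gives the Levy criterion for all postsingularly finite *entire* models.

For maps with poles there were partial results. Chen, Jiang and Keen [CJK] gave a bounded geometry criterion for special families. Prochorov treated certain maps with four postsingular points [P1], and the addition of marked points to a realized map [P2]. Schleicher and Shemyakov [SS] announced the multicurve criterion for compositions of structurally finite and rational maps.

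Theorem A removes all these restrictions. The rational analogue of Theorem B is due to Cui–Tan [CT] and Zhang–Jiang [ZJ], and attracting exponential maps were classified by Schleicher [Sc]. To my knowledge Theorem B is new even for entire functions.

### Method

The plan of the existence proof for Theorem A is the same as in [vS]. An unbounded pullback orbit yields measured foliations, as in Karlsson's work [Ka]. One forms a limiting density along a Teichmüller ray, distinguishes closed vertical leaves from the rest, and follows a nonvertical cylinder until its modulus drops.

For entire maps, iterates are defined on the plane and lifts bound discs that are mapped properly. Neither holds here. We use three tools that need no information about the domain:

- a variational construction of the density (§3);
- a length inequality allowing infinitely many essential lifts (§4);
- a limiting tower of rational maps obtained from compactness of univalent functions (§5).

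Theorem B is reduced to Theorem A by cutting holes in the domain of $f$ (§7). This step needs general domains even when $f$ is entire.

## 2. Preliminaries

Until §7 the set $A$ is finite, except in Proposition 6.1. Put $a=|A|$. After an isotopy rel $A$ we may assume that $\theta$ is quasiconformal.

### Lifts

**Lemma 2.1.**

(a) *Let $D$ be an open Jordan disc with $\partial D\cap A=\emptyset$ and $|D\cap A|\le1$. Each component of $f^{-1}(D)$ is simply connected and contains at most one point of $A$. Each lift of $\partial D$ bounds such a component.*

(b) *The map $g$ has infinite degree on every component of $\Omega$.*

*Proof.* (a) A component of $g^{-1}(D\setminus A)$ is either simply connected or a finite cover of a punctured disc. In the second case its puncture is a point of the sphere to which $g$ extends, so that point belongs to $\Omega$. Since marked points in the domain map to marked points, (a) follows.

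(b) A domain in $\hat{\mathbb C}$ that finitely covers a finitely punctured sphere has finite complement, and the covering map is rational. A component of finite degree would therefore force $\Omega=\hat{\mathbb C}$. ∎

Thus lifts of inessential curves are inessential. The classes and degrees of lifts depend only on the homotopy class of the curve. If two classes have intersection number zero, so do their lifts. A multicurve has at most $a-3$ elements.

**Lemma 2.2.** *Let $\chi$ be quasiconformal and isotopic to the identity rel $A$. Put $U=g^{-1}(\hat{\mathbb C}\setminus A)$. There is a quasiconformal $\hat\chi$ with $g\hat\chi=\chi g$ that is isotopic to the identity rel $\hat{\mathbb C}\setminus U$ and satisfies $\bar\partial\hat\chi=0$ a.e. off $U$.*

*Proof.* By [EM] the isotopy can be chosen uniformly quasiconformal. Its tracks then have bounded hyperbolic diameter in the universal cover of $\hat{\mathbb C}\setminus A$. Lift it to $U$. The lifted tracks have bounded hyperbolic diameter in $U$, so their spherical diameters tend to zero near $\partial U$. Hence the lifted isotopy extends by the identity. The remaining assertions follow from Rickman's lemma [DH2, Lemma 2]. ∎

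### The pullback map

Let $\mathcal T$ be the Teichmüller space of $(\hat{\mathbb C},A)$, with distance $d=\frac12\inf\log K$. Given a quasiconformal $\phi$, let $\psi$ have Beltrami coefficient $g^*\mu_\phi$ on $\Omega$ and $0$ elsewhere. Following Thurston and Epstein, set
$$\sigma[\phi]=[\psi\theta],\qquad g_\phi=\phi g\psi^{-1}.$$
By Lemma 2.2, $\sigma$ is well defined, and the finite type map $g_\phi$ depends only on $[\phi]$ up to Möbius coordinates. A fixed point of $\sigma$ gives a realization with $\phi_0,\phi_1$ quasiconformal.

We regard $X\in\mathcal T$ as a marked sphere, and use markings to identify curve classes on different spheres. Then $g_\phi$ maps an open subset of $\sigma X$ to $X$ and lifts curves as $f$ does. A quasiconformal map $X\to X'$ respecting the markings lifts to such a map $\sigma X\to\sigma X'$. The lift has the same maximal dilatation and is conformal a.e. off the domain of $g_\phi$.

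**Lemma 2.3.** *If $X\ne X'$, then $d(\sigma X,\sigma X')<d(X,X')$. Consequently either all orbits are unbounded, or they all converge to one fixed point.*

*Proof.* Lifting the Teichmüller map, with differential $q$, gives the weak inequality. If equality holds, the lift is extremal, so it is a Teichmüller map with an integrable differential $p$. On each component of the domain, $p/g_\phi^*q$ is then positive a.e., hence constant. But $g_\phi^*q$ has infinite area there by Lemma 2.1(b), a contradiction.

Closed balls in $\mathcal T$ are compact. The last statement follows from Edelstein's theorem [Ed]: for a map that strictly decreases distances, an orbit with an accumulation point converges to the unique fixed point. ∎

If $a=3$, then $\mathcal T$ is a point. We assume $a\ge4$ in the existence proof.

### Extremal length

Let $q=(dx+i\,dy)^2$ be an integrable holomorphic quadratic differential on $X\setminus A$. Write $F(q)=|dx|$ for its vertical measured foliation. If $\|q\|=1$, the coordinates $e^tx+ie^{-t}y$ define the unit speed Teichmüller ray $X_t$ and a differential $q_t$ on $X_t$. The point $X_t$ and the foliation $F(q)$ depend continuously on $q$.

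We use the following standard facts [HM, Ke, GM, St].

**(E1)** Every measured foliation $\Phi\neq0$ equals $F(p)$ for a unique $p$ on a given $Y\in\mathcal T$. The function $\operatorname{Ext}_Y(\Phi)=\|p\|$ is jointly continuous and extends the extremal length of curves. Moreover $\operatorname{Ext}_{Y'}\le e^{2d(Y,Y')}\operatorname{Ext}_Y$, and $\operatorname{Ext}_{X_t}(F(q))=e^{-2t}$.

**(E2)** $\operatorname{Ext}_Y(\Phi)=\sup_\gamma i(\Phi,\gamma)^2/\operatorname{Ext}_Y(\gamma)$, where $\gamma$ runs over essential curves.

**(E3)** The infimum $\ell_q(\gamma)$ of flat lengths in the class $\gamma$ is at most $i(F(q),\gamma)+i(F(-q),\gamma)$.

Flat discs and cylinders are always open and contain no zeros or marked points. By Gauss–Bonnet, the cores of disjoint maximal flat cylinders form a multicurve.

"Almost every path" means every path outside a family of modulus zero. We use these facts from [Fu] and [Vä, §28]:

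- Such families are preserved by quasiconformal maps and do not affect extremal length.
- A quasiconformal map is absolutely continuous on almost every path.
- A null set has zero length on almost every path.
- An $L^2$-convergent sequence of densities has a subsequence converging in $L^1$ on almost every path.
- A family of modulus zero contains only a null set of leaves of a smooth product foliation of a rectangle or annulus.

## 3. A limiting density

Throughout §§3–5, fix a ray $(X_t,q_t)$ starting at $(X,q)$, an integer $N\ge1$, and a measured foliation $\Phi\ne0$. Put $Y_t=\sigma^NX_t$ and assume
$$e^{2t}\operatorname{Ext}_{Y_t}(\Phi)\le1\qquad(t\ge0).\tag{1}$$

Composing $N$ maps $g_\phi$ gives a holomorphic covering $G_t$ from an open subset of $Y_t\setminus A$ onto $X_t\setminus A$. Write $G:U\to X\setminus A$ for $G_0$. The Teichmüller map lifts to a map $\psi_t:Y_0\to Y_t$. On $U$ this is the affine stretch in the flat coordinates $x+iy$ of $G^*q$. Off $U$ it is conformal a.e.

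Define a length element $\omega_t$ and an area element $dm$ on $Y_0$ as follows. On $U$ put
$$\omega_t=(dx^2+e^{-4t}dy^2)^{1/2},\qquad dm=dx\,dy.$$
Off $U$, let $\omega_t$ be $e^{-t}$ times spherical length, and let $dm$ be spherical area. Then $\psi_t$ carries $\omega_t$ to a measurable conformal metric on $Y_t$, and the area element of $\omega_t$ is $e^{-2t}dm$.

Let $p_t$ be the differential on $Y_t$ with $F(p_t)=e^t\Phi$. Define $\rho_t\ge0$ by
$$e^{-t}\psi_t^*|p_t|^{1/2}=\rho_t\,\omega_t.$$
In $L^2(dm)$ we have $\|\rho_t\|^2=\|p_t\|\le1$. On $U$ write
$$R_t=\frac{p_t}{G_t^*q_t}\circ\psi_t=(u_t+iv_t)^2,$$
so that $\rho_t^2=|R_t|=u_t^2+v_t^2$. The sign of the square root will not matter.

**Proposition 3.1.** *As $t\to\infty$, $\rho_t$ converges in $L^2(dm)$ to a function $\rho$ that vanishes off $U$ and has $\|\rho\|\le1$. Moreover $\int_Uv_t^2\,dm\to0$.*

*Proof.* Let $\mathcal A_s$ be the convex set of Borel functions $\eta\ge0$ in $L^2(dm)$ such that
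$$\int_b\eta\,\omega_s\ge i(\Phi,\gamma)$$
for every essential $\gamma$ and almost every closed path $b$ in its class. For $\eta\in\mathcal A_s$, the definition of extremal length gives
$$\operatorname{Ext}_{Y_s}(\gamma)\ge \frac{i(\Phi,\gamma)^2}{e^{-2s}\|\eta\|^2}.$$
By (E2), it follows that $\|\eta\|\ge\|\rho_s\|$.

Let $t\ge s$. The transverse measure $e^{-t}|\operatorname{Re}\sqrt{p_t}|$ represents $\Phi$. Its pullback under $\psi_t$ equals $|u_t\,dx-e^{-2t}v_t\,dy|$ on $U$, and is at most $\rho_t\omega_t$ off $U$. By Cauchy–Schwarz, $\mathcal A_s$ therefore contains
$$\rho_{t,s}=\begin{cases}(u_t^2+e^{-4(t-s)}v_t^2)^{1/2}&\text{on }U,\\ e^{-(t-s)}\rho_t&\text{off }U.\end{cases}$$
It also contains the larger function $\rho_t$.

In particular, $\rho_s$ is the element of least norm in $\mathcal A_s$. Convexity gives $\langle\rho_t-\rho_s,\rho_s\rangle\ge0$, and hence
$$\|\rho_t-\rho_s\|^2\le\|\rho_t\|^2-\|\rho_s\|^2.$$
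The norms are increasing and bounded, so $\rho_t$ converges. Finally, $\|\rho_{t,t-1}\|\ge\|\rho_{t-1}\|$ gives
$$(1-e^{-4})\int_Uv_t^2\,dm+(1-e^{-2})\int_{Y_0\setminus U}\rho_t^2\,dm\le\|\rho_t\|^2-\|\rho_{t-1}\|^2\to0.\qquad∎$$

Fix a Borel representative of $\rho$ vanishing off $U$. Choose times $s_n\to\infty$ such that $\int|\rho_{s_n}-\rho|\,\omega_0\to0$ on almost every path. Call a compact rectifiable path in $Y_0\setminus A$ *good* if:

- this convergence holds on it, and $\int\rho\,\omega_0<\infty$;
- each $\psi_{s_n}$ is absolutely continuous on it, and is differentiable and satisfies the formula defining $\rho_{s_n}$ at almost all its points.

Almost every path is good. Subpaths and finite concatenations of good paths are good. For a good closed path $b$ in an essential class $\beta$, we have $i(\Phi,\beta)\le\int_b\rho_{s_n}\omega_{s_n}$. Since $\omega_t\le\omega_0$ everywhere and $\omega_t\downarrow|dx|$ on $U$, the limit gives
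$$i(\Phi,\beta)\le\int_b\rho\,|dx|.\tag{2}$$

## 4. Density over vertical cylinders

Let $V\subset X$ be the union of the maximal cylinders of closed vertical leaves of $q$. Each component of $G^{-1}(V)$ is a strip or a cylinder. Let $C_1,C_2,\dots$ be the cylinders among them, with cores $c_1,c_2,\dots$.

**Proposition 4.1.** *If $\rho=0$ a.e. off $G^{-1}(V)$, then for every essential curve $\beta$,*
$$i(\Phi,\beta)^2\le\sum_k i(c_k,\beta)^2\operatorname{mod}C_k.$$

*Proof.* At time $t$, a fixed point of a strip is the centre of a flat disc whose radius is a constant times $e^t$. On that disc $R_t$ is holomorphic in the coordinate $e^tx+ie^{-t}y$, with $\int|R_t|\le1$. By the mean value inequality, $R_t\to0$ at the point. So we may take $\rho=0$ off $\bigcup C_k$.

Choose a smooth good curve $b$ in the class $\beta$, and let $\varepsilon>0$. Choose finitely many closed straight subcylinders $B_k\subset C_k$ such that
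$$\int_{b\setminus\bigcup B_k}\rho\,\omega_0<\varepsilon.$$
We may take their boundary circles good and, by Sard's theorem, transverse to $b$. Averaging over horizontal segments and applying Cauchy–Schwarz gives a good horizontal segment $\alpha_k$ across $B_k$ with
$$\int_{\alpha_k}\rho\,|dx|\le\|\rho\|_{L^2(C_k)}(\operatorname{mod}C_k)^{1/2}.$$

Consider closed paths in the class $\beta$ composed of finitely many pieces of the following kinds:

- arcs of $b\setminus\bigcup\operatorname{int}B_k$, each used at most once;
- paths in the circles $\partial B_k$;
- copies of $\alpha_k^{\pm1}$.

Such paths exist: homotope each part of $b$ inside a $B_k$. Choose one, $b'$, with the fewest pieces of the third kind.

Then $\alpha_k^{\pm1}$ occurs at most $i(c_k,\beta)$ times. Otherwise $b'$ is not in minimal position with the core of $B_k$, so a subarc between consecutive crossings is homotopic, rel endpoints, into that core. (If the core is inessential, take a subarc in the disc or punctured disc it bounds.) Thus a subpath beginning with $\alpha_k^{\pm1}$ and ending with $\alpha_k^{\mp1}$ can be replaced by a path in $\partial B_k$, contradicting minimality.

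The path $b'$ is good, and $dx=0$ on $\partial B_k$. By (2),
$$i(\Phi,\beta)\le\varepsilon+\sum_ki(c_k,\beta)\,\|\rho\|_{L^2(C_k)}(\operatorname{mod}C_k)^{1/2}.$$
Apply Cauchy–Schwarz, use $\|\rho\|\le1$, and let $\varepsilon\to0$. ∎

## 5. Density elsewhere forces a Levy cycle

**Proposition 5.1.** *Suppose that $N\ge a^2$ and*
$$\sup_{t\ge0}\ e^{2t}\operatorname{Ext}_{\sigma^kX_t}(F(q))<\infty\qquad(0\le k\le N).\tag{3}$$
*If $\rho>0$ on a set of positive measure outside $G^{-1}(V)$, then $f$ has a Levy cycle.*

We identify the surfaces $X_t$ by the Teichmüller maps, which preserve flat area.

**Lemma 5.2.** *Let $B\subset X\setminus V$ have area $|B|>0$. There are $r>0$ and $t_n\to\infty$ such that the points of $B$ that are centres of embedded flat discs of radius $r$ in $X_{t_n}$ have area at least $r$.*

*Proof.* The cone angles do not depend on $t$. So we can fix $\varepsilon<1/2$ such that, for all $t$, the $10\varepsilon$-neighbourhood of the zeros and marked points has area less than $|B|/3$.

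At a point $z$ outside this neighbourhood, the exponential map is a local isometry on the disc of radius $10\varepsilon$. Suppose it identifies two points of the disc of radius $\varepsilon$. Then, on the disc of radius $8\varepsilon$, it is invariant under a nontrivial map $w\mapsto\pm w+c$ with $|c|<2\varepsilon$. The minus sign would contradict local injectivity at $c/2$. Hence $z$ lies in a maximal cylinder with circumference less than $2\varepsilon$ and width greater than $2\varepsilon$.

Distinct cylinders of this kind are disjoint, because a closed geodesic of one is too short to cross another. There are therefore at most $a-3$ of them.

Consequently, at any time $t$, one of two things happens. Either a subset of $B$ of area at least $|B|/3$ consists of centres of embedded $\varepsilon$-discs, or some cylinder $C$ of circumference less than $1$ satisfies $|B\cap C|\ge\alpha:=|B|/(3a)$.

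In the second case $C$ is not vertical, since it meets $B$. So its circumference equals $1$ at some later time. At that time all points of $C$, except for two boundary collars of total area $\alpha/2$, are centres of embedded discs of radius $\alpha/4$. Take $r=\min(\varepsilon,\alpha/4)$. ∎

*Proof of Proposition 5.1.*

**Step 1: normalization.** Choose $\delta>0$ and a set $\hat B\subset U\setminus G^{-1}(V)$ of positive measure on which $\rho>2\delta$ and $G$ is injective. Apply Lemma 5.2 to $G(\hat B)$. Since $\rho_t\to\rho$ in measure, for large $n$ there is $z_n\in\hat B$ such that $\rho_{t_n}(z_n)>\delta$ and $G(z_n)$ is the centre of a flat $r$-disc in $X_{t_n}$.

Put $S_k^n=\sigma^kX_{t_n}$ for $0\le k\le N$. Let $g_k^n$ be the finite type map from $S_k^n$ to $S_{k-1}^n$, and put $G_k^n=g_1^n\circ\dots\circ g_k^n$. The flat disc and its lifts give univalent maps
$$j_k^n:\Delta=\{|z|<r\}\to S_k^n\setminus A$$
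with $(j_0^n)^*q_{t_n}=dz^2$, $g_k^nj_k^n=j_{k-1}^n$, and $j_N^n(0)=\psi_{t_n}(z_n)$.

Identify $S_k^n$ with $\hat{\mathbb C}$ so that $j_k^n(z)=z+O(z^3)$. Univalent meromorphic functions with this normalization form a compact family. Pass to a subsequence along which:

- each marked point of $S_k^n$ converges, the limits forming a set $A_k$;
- $j_k^n\to j_k$, where $j_k$ is univalent and omits $A_k$ by Hurwitz's theorem;
- $q_{t_n}\to q_\infty$ and $p_{t_n}\to p_\infty$ locally uniformly off $A_0$ and $A_N$, respectively.

The last item uses the bounds on the $L^1$ norms, and both limits are integrable. Clearly $j_0^*q_\infty=dz^2$.

The coefficient of $(j_N^n)^*p_{t_n}$ is $R_{t_n}$, read in the flat coordinate. It has modulus at least $\delta^2$ at $0$. Its imaginary part $2u_{t_n}v_{t_n}$ tends to zero in $L^1(\Delta)$ by Proposition 3.1. Hence
$$j_N^*p_\infty=c\,dz^2\tag{4}$$
for a constant $c\ne0$. A nonzero integrable rational quadratic differential has at least four poles, so $|A_0|\ge4$ and $|A_N|\ge4$.

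**Step 2: the maps $g_k^n$ converge to rational maps.** Let $\pi_0:\mathbb D\to V_0=\hat{\mathbb C}\setminus A_0$ be a universal covering with $\pi_0(0)=0$. On each relatively compact subdisc about $0$, and for large $n$, it lifts under $G_k^n$ to a map $\pi_k^n$ with $\pi_k^n(0)=0$. Put $\pi_0^n=\pi_0$. Near $0$,
$$\pi_k^n=j_k^n\circ(j_0^n)^{-1}\circ\pi_0,$$
which has a nonconstant limit. Also, $\pi_k^n$ is univalent wherever $\pi_0$ is.

If univalent maps on a disc converge to a nonconstant limit on a smaller disc, they converge on the whole disc to a univalent limit. Indeed, outside the smaller disc they omit a fixed open set, so Montel's theorem applies. Using chains of discs, we conclude that $\pi_k^n$ converges on $\mathbb D$ to a locally univalent map $\pi_k$. Its image $V_k$ omits $A_k$.

Locally $g_k^n=\pi_{k-1}^n\circ(\pi_k^n)^{-1}$. So on each compact subset of $V_k$ the maps $g_k^n$ are eventually defined, and they converge to a surjection $g_k^\infty:V_k\to V_{k-1}$.

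Put $G_k^\infty=g_1^\infty\circ\dots\circ g_k^\infty$, so that $G_k^\infty\pi_k=\pi_0$. Over a disc in $V_0$, the inverse branches of $\pi_0$ followed by $\pi_k$ give sections of $G_k^\infty$ through every point of the preimage. Any two of these sections are equal or disjoint. Hence $G_k^\infty:V_k\to V_0$ is a covering.

By (4) and analytic continuation,
$$p_\infty=c\,(G_N^\infty)^*q_\infty\quad\text{on }V_N.$$
As $p_\infty$ is integrable, $G_N^\infty$ has finite degree, and so does each $G_k^\infty$. Therefore $\hat{\mathbb C}\setminus V_k$ is finite and all these maps are rational.

At every point $z$,
$$\operatorname{ord}_zp_\infty+2=\deg_zG_N^\infty\cdot\big(\operatorname{ord}_{G_N^\infty(z)}q_\infty+2\big).$$
The last factor is at least $1$. Since $p_\infty$ has at most $a$ poles, all simple, its zeros have order at most $a-4$. Thus
$$\text{every local degree of every }G_k^\infty\text{ is at most }a-2.\tag{5}$$

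**Step 3: a chain of essential curves.** Let $W_0$ be the sphere minus small disjoint open round discs about the points of $A_0$, chosen so that $q_\infty$ has no zero on $\partial W_0$. Then $W_k=(G_k^\infty)^{-1}(W_0)$ is the sphere minus one disc about each point of $\hat{\mathbb C}\setminus V_k$.

For large $n$, there is a component $W_k^n$ of $(G_k^n)^{-1}(W_0)$ that is a small perturbation of $W_k$. The coverings $g_k^n:W_k^n\to W_{k-1}^n$ have the same degrees on boundary curves as their limits.

We claim that some boundary curve of $W_{N-1}^n$ is essential. If not, each bounds a disc with at most one marked point. There are two cases.

- One of these discs contains the interior of $W_{N-1}^n$. By Lemma 2.1(a), the interior of $W_N^n$ then contains no essential curve. This is false: since $|A_N|\ge4$, at least four complementary discs of $W_N^n$ contain marked points.
- These discs are the complementary discs of $W_{N-1}^n$. By Lemma 2.1(a), every complementary disc of $W_N^n$ then lies in the domain of $g_N^n$. That domain would be the whole sphere, which is also false.

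This proves the claim. Let $\gamma_{N-1}^n$ be an essential boundary curve, and put $\gamma_{k-1}^n=g_k^n(\gamma_k^n)$. All these curves are essential. After passing to a subsequence, each $\gamma_k^n$ converges to a fixed boundary curve of $W_k$, and $\gamma_0^n$ is a fixed circle. By (5), the product of the degrees along the chain is at most $a-2$.

**Step 4: the classes are pairwise disjoint.** The marked points in the complementary disc bounded by $\gamma_k^n$ all converge to one point. Hence
$$\operatorname{Ext}_{S_k^n}(\gamma_k^n)\to0.$$

By (E1) and Lemma 2.3, $e^{-2t}\operatorname{Ext}_{\sigma^kX_t}(F(-q))$ is bounded. Together with (3), (E2) and (E3), this gives, for every essential class $\gamma$,
$$\ell_{q_t}(\gamma)\le e^t\,i(F(q),\gamma)+e^{-t}\,i(F(-q),\gamma)\le C\operatorname{Ext}_{\sigma^kX_t}(\gamma)^{1/2},$$
with $C$ independent of $t$ and $\gamma$.

So the class of $\gamma_k^n$ has representatives on $X_{t_n}$ whose flat lengths tend to zero. Near the circle $\gamma_0^n$, the flat metrics converge to a nonsingular metric. A very short closed curve meeting that circle therefore lies in an unmarked disc. Since our classes are essential, $i(\gamma_k^n,\gamma_0^n)=0$ for all $k$ and all large $n$.

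Fix such an $n$. For $j<k$, the classes $\gamma_k^n$ and $\gamma_j^n$ are $j$-fold lifts of $\gamma_{k-j}^n$ and $\gamma_0^n$. Hence $i(\gamma_k^n,\gamma_j^n)=0$, and the chain contains at most $a-3$ distinct classes.

At most $a-3$ of its steps have degree greater than one. Since $N-1\ge(a-2)(a-3)$, there are $a-3$ consecutive steps of degree one. Two of the $a-2$ curves in this stretch are homotopic. A shortest repetition is a Levy cycle. ∎

## 6. Proof of Theorem A

### Existence

Suppose that $f$ has no obstruction and that $\sigma$ has no fixed point. Fix $X\in\mathcal T$, and put $\tau_n=\sigma^nX$ and $d_n=d(X,\tau_n)$. By Lemma 2.3, $d_n$ is unbounded and $d(\tau_n,\tau_{n+1})\le d_1$.

Choose $n_j\to\infty$ with $d_{n_j}\ge d_n$ for all $n\le n_j$. For each fixed $N$ we have $d_{n_j-N}\to\infty$. Let $\varphi_n$ be the unit differential on $X$ whose ray passes through $\tau_n$. By a diagonal argument we may assume
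$$\varphi_{n_j-N}\to q^N\qquad\text{for every }N\ge0.$$
Let $X_t^N$ be the ray of $q^N$, and put $F^N=F(q^N)$.

Fix $t\geq 0$ and integers $k,L,N\ge0$. For large $n=n_j$, let $\xi$ be the point at distance $t$ from $X$ on the geodesic to $\tau_{n-N}$. Then
$$d(\sigma^k\xi,\tau_{n-L})\le d_{n-N}-t+|k-N+L|\,d_1.$$
Since $\operatorname{Ext}_{\tau_{n-L}}(F(\varphi_{n-L}))=e^{-2d_{n-L}}$, (E1) gives
$$e^{2t}\operatorname{Ext}_{\sigma^k\xi}(F(\varphi_{n-L}))\le\exp\big(2(d_{n-N}-d_{n-L})+2|k-N+L|\,d_1\big).$$
The right side is bounded independently of $n$ and $t$. It is at most $1$ when $k=N$ and $L=0$. Letting $j\to\infty$, we obtain
$$\sup_{t\ge0}\ e^{2t}\operatorname{Ext}_{\sigma^kX_t^N}(F^L)<\infty,\tag{6}$$
$$e^{2t}\operatorname{Ext}_{\sigma^NX_t^N}(F^0)\le1.\tag{7}$$

Let $\Gamma_0$ be the set of classes of cores of vertical cylinders of all the $q^N$. Let $\Gamma$ consist of these classes and all their essential iterated lifts. We show that the classes in $\Gamma$ are pairwise disjoint.

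Let $\gamma$ be an essential $k$-fold lift of a core of $q^N$. Lifting the cylinder gives $\operatorname{Ext}_{\sigma^kX_t^N}(\gamma)=O(e^{-2t})$. By (6) and (E2), $i(\gamma,F^L)=0$ for every $L$. So $\gamma$ is disjoint from every class in $\Gamma_0$. Now take a $k$-fold lift and an $l$-fold lift of classes in $\Gamma_0$, with $l\le k$. They are $l$-fold lifts of a class in $\Gamma$ and a class in $\Gamma_0$, so they are disjoint too.

Thus $\Gamma$ is a multicurve, possibly empty, and it contains all essential lifts of its members.

Fix a curve $\beta$ with $i(F^0,\beta)>0$, and let $N\ge a^2$. Apply §§3–5 with $q=q^N$ and $\Phi=F^0$. Hypotheses (1) and (3) hold by (7) and (6). Since $f$ has no Levy cycle, Proposition 5.1 shows that Proposition 4.1 applies. In particular $\Gamma\neq\emptyset$.

Let $m^{(N)}\in\mathbb R^\Gamma$ be the vector of moduli of the vertical cylinders of $q^N$. A degree $e$ cover divides modulus by $e$. So the essential cylinders in Proposition 4.1 have total modulus $\|M_\Gamma^Nm^{(N)}\|_1$, and
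$$0<i(F^0,\beta)^2\le\max_{\gamma\in\Gamma}i(\gamma,\beta)^2\cdot\|M_\Gamma^Nm^{(N)}\|_1.$$
The vectors $m^{(N)}$ are bounded, because $m^{(N)}_\gamma\le1/\operatorname{Ext}_X(\gamma)$. Hence $M_\Gamma^N$ does not tend to zero, and $\Gamma$ is an obstruction.

This contradiction shows that $\sigma$ has a fixed point. It gives a realization, and it attracts every orbit by Lemma 2.3.

### Necessity

This is the classical length–area argument; compare [DH1] and [Mc, Appendix B].

**Proposition 6.1.** *If $A$ is as in Theorem A or Theorem B and $(f,A)$ has a realization, then it has no obstruction.*

*Proof.* We may assume that $f$ is holomorphic. Suppose $M_\Gamma v=\lambda v$ with $\lambda\ge1$ and $0\ne v\ge0$. After discarding curves we may assume that $v>0$.

By Strebel's moduli theorem [St, §21], there is an integrable holomorphic quadratic differential $q$ on $\hat{\mathbb C}\setminus A$ with the following properties. Its closed trajectories form cylinders $C_i$ homotopic to $\gamma_i$, which fill the surface up to measure zero. Their moduli $m_i$ are proportional to $v_i$. The circumference $\ell_i$ of $C_i$ is the least flat length in its class.

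A component $C$ of $f^{-1}(C_j)$ that is an annulus homotopic to $\gamma_i$ satisfies
$$\int_C|q|\ge\ell_i^2\operatorname{mod}C,$$
with equality only if $|q|/|f^*q|$ is constant on $C$. These annuli are disjoint, so
$$\|q\|\ge\sum_i\ell_i^2(M_\Gamma m)_i\ge\sum_i\ell_i^2m_i=\|q\|.$$
Equality holds throughout. Hence $q=c\,f^*q$ with $c\ne0$ on some annulus. By analytic continuation this holds a.e. on a whole component of the domain. By Lemma 2.1(b), $q$ then has infinite area, a contradiction. ∎

### Uniqueness

Suppose that $\hat{\mathbb C}\setminus\Omega$ is countable. Then any isotopy rel $S(g)$ starting at the identity lifts to an isotopy of the whole sphere. To see this, lift it to $U=g^{-1}(\hat{\mathbb C}\setminus S(g))$, whose complement is countable. A point outside $U$ has arbitrarily small Jordan neighbourhoods with boundary in $U$. The points whose tracks meet such a boundary form a compact subset of $U$. So the lifted isotopy extends continuously by the identity.

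Let $h=\phi_0f\phi_1^{-1}$ be a realization. By lifting an isotopy we may assume that $\phi_0$ is quasiconformal. Then $\psi=\phi_1\theta^{-1}$ is quasiconformal on $\Omega$, with coefficient $g^*\mu_{\phi_0}$. It is quasiconformal on the sphere, since countable compact sets are removable. Thus $[\phi_0]$ is the unique fixed point of $\sigma$, and $h=g_{\phi_0}$. Since $\phi_0=\phi_1$ on $A$, this determines $h$ up to Möbius conjugacy. Theorem A is proved. ∎

## 7. Proof of Theorem B

Necessity is Proposition 6.1. Assume that $(f,A)$ has no obstruction.

Around each accumulation point $c$ of $A$, choose small closed round discs $E_c\subset\operatorname{int}D_c$. Choose them so that the $D_c$ are disjoint, $f$ is holomorphic near each $D_c$, and
$$f(D_c)\subset\operatorname{int}E_{f(c)},\qquad A\cap D_c\subset\operatorname{int}E_c.$$
Put $D=\bigcup D_c$ and $E=\bigcup E_c$. The set $A\setminus E$ is finite, and $\theta$ is conformal near $D$. After an isotopy rel $A\cup D$ we may assume that $\theta$ is quasiconformal.

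**Step 1: remove $E$ from the domain.** For each $c$, choose a small arc $s\subset\theta(\operatorname{int}D_c)$ that $g$ maps univalently onto a segment $s'$ avoiding $S(g)$. Choose a three-point set $T\subset\operatorname{int}E_{f(c)}\setminus s'$. Let $\Lambda:\mathbb D\to\hat{\mathbb C}\setminus T$ be a universal covering, and let $s''$ be a component of $\Lambda^{-1}(s')$.

Slit the source sphere of $g$ along $s$. Slit a second sphere, containing $\mathbb D$, along $s''$. Glue the banks crosswise so that $g$ and $\Lambda$ agree on them.

Doing this for every $c$ produces a Riemann sphere and a finite type map $\tilde g$ on an open subset of it. The new singular values are the points of the sets $T$ and the endpoints of the segments $s'$. They all lie in $\operatorname{int}E$. Each disc $\theta(D_c)$ has been replaced by a disc containing a closed cap $\hat{\mathbb C}\setminus\mathbb D$, on which $\tilde g$ is undefined.

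Choose a quasiconformal map $\tilde\theta$ onto the new sphere that agrees with $\theta$ off $\operatorname{int}D$ and sends each $E_c$ onto its cap. The model $\tilde f=\tilde g\tilde\theta$ has domain $\operatorname{dom}f\setminus E$ and equals $f$ off $\operatorname{int}D$. It has the finite marked set
$$\tilde A=(A\setminus E)\ \cup\ f\big((A\setminus E)\cap\operatorname{dom}f\big)\ \cup\ S(\tilde g).$$
We have $\tilde A\setminus E=A\setminus E$, and each $E_c$ contains at least three points of $\tilde A$.

The construction has one more property:

$(*)$ *There is a path in $D_c\setminus E_c$ that starts on $\partial D_c$, tends to $E_c$, and is mapped by $\tilde f$ into $E$.*

Indeed, first go from $\partial D_c$ to an endpoint of the slit. Then follow the $\Lambda$-lift of a path in $E_{f(c)}$ that leaves the corresponding endpoint of $s'$, avoids $s'$, and tends to a point of $T$.

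**Step 2: $(\tilde f,\tilde A)$ has no obstruction.** Suppose that $\Gamma$ is one, and restrict it to the support of a nonnegative leading eigenvector. Each curve of $\Gamma$ is then homotopic to a lift of a curve of $\Gamma$. Replacing the curves by these lifts, we may assume that they avoid $E$.

Every $E_c$ contains infinitely many points of $A$, so $\Gamma$ is also a multicurve rel $A$. An $\tilde f$-lift of one of its curves misses $\partial D$, since $f(\partial D)\subset E$. If the lift lies in $D_c$, then by $(*)$ it does not surround $E_c$, so it is inessential. Thus every essential $\tilde f$-lift is an $f$-lift, of the same degree.

Essential curves that avoid $E$ and are homotopic rel $\tilde A$ are also homotopic rel $A\cup E$. This is because a bigon or annulus between them that contains no point of $\tilde A$ contains no $E_c$. So the matrix of $\Gamma$ for $(f,A)$ dominates its matrix for $(\tilde f,\tilde A)$. This contradicts our assumption.

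**Step 3: restore the attracting cycles.** The proof of Theorem A gives quasiconformal maps $\phi_0,\phi_1$, isotopic rel $\tilde A$, such that $h=\phi_0\tilde f\phi_1^{-1}$ is holomorphic. Apply Lemma 2.2 to $h$ and $\phi_1\phi_0^{-1}$. We obtain a quasiconformal $\phi_2$ with
$$h=\phi_1\tilde f\phi_2^{-1}.$$
Because $E$ lies outside the domain of $\tilde f$, the maps $\phi_1$ and $\phi_2$ are isotopic rel $\tilde A\cup E=A\cup E$.

Consider the quasiregular map $\hat f=\phi_1f\phi_2^{-1}$. Off $\phi_2(D)$ it equals $h$, so it is holomorphic there. On $\phi_2(D)$ it equals $\phi_2f\phi_2^{-1}$. It therefore maps $\phi_2(D)$ into itself and preserves the push-forward under $\phi_2$ of the standard conformal structure.

Pull this structure back to all points whose orbits enter $\phi_2(D)$, using the first entry, and use the standard structure elsewhere. The result is $\hat f$-invariant. It has bounded dilatation, because the maps used to pull it back are holomorphic. Let $\chi$ integrate it. Then
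$$(\chi\phi_1)\circ f\circ(\chi\phi_2)^{-1}$$
is holomorphic. The maps $\chi\phi_1$ and $\chi\phi_2$ are conformal on $\operatorname{int}E$ and isotopic rel $A\cup E$. This is the required realization.

**Uniqueness.** Let $\hat{\mathbb C}\setminus\Omega$ be countable, and let $h,h'$ be two such realizations. Take the discs small, and transport $A$ and $E$ to the sphere of $h$. Then $\phi_0h=h'\phi_1$ for homeomorphisms $\phi_0,\phi_1$ that are conformal near $E$ and isotopic rel $A\cup E$.

This isotopy class contains quasiconformal maps. Let $\phi$ be one of least dilatation. Lifting the isotopy as in §6 gives $\phi'$ in the same class with $\phi h=h'\phi'$. The map $\phi'$ is also extremal, and it is conformal on $h^{-1}(\operatorname{int}E)$, a neighbourhood of $E$.

So the class has boundary dilatation $1$ on the surface $\hat{\mathbb C}\setminus(A\cup E)$. If its extremal dilatation exceeded $1$, Strebel's frame mapping theorem [GL] would make $\phi'$ a Teichmüller map on that surface. Its Beltrami coefficient would then have constant positive modulus a.e., which is false near $E$. Hence $\phi$ and $\phi'$ are Möbius maps. They agree on $E$, so they are equal and conjugate $h$ to $h'$. ∎

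## 8. Proof of Corollary C

**No critical points.** Let $\delta\subset\mathbb C$ be a closed component of $g^{-1}(\gamma)$. The component of $g^{-1}(\hat{\mathbb C}\setminus\gamma)$ adjacent to $\delta$ from the inside is bounded. It maps properly and without branching onto a disc, hence homeomorphically. So every lift has degree one. The directed graph of an obstruction matrix contains a cycle, and a shortest such cycle is a Levy cycle.

**Entire maps.** The argument is the known one; compare [Sh, vS]. By the maximum principle, distinct $n$-fold lifts of a curve bound disjoint bounded discs. So at most one of them lies in a given essential class.

If $\Gamma$ contains no Levy cycle, every chain of $|\Gamma|$ successive lifts within $\Gamma$ has total degree at least two. Every entry of $M_\Gamma^n$ is then at most $2^{-\lfloor n/|\Gamma|\rfloor}$, so $\Gamma$ is not an obstruction.

**Levy cycles do not suffice in general.** Let $e(z)=2\pi i\,e^z$ and $w=2\pi i$, so that $e(0)=e(w)=w$. Choose a homeomorphism $\theta$ supported near $w$ such that $e\circ\theta$ is the identity on a small disc $\Delta$ about $w$. Pick $w'\in\Delta\setminus\{w\}$ and put $A=\{0,w,w',\infty\}$.

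Let $L$ be the degree four Lattès map induced by doubling on the elliptic curve branched over $A$. Then $A$ contains $L(A)$ and the critical values of $L$. Every essential curve has exactly two $L$-lifts, each of degree two and homotopic to it.

The map $f=(L\circ e)\circ\theta$ is a meromorphic model with marked set $A$. Every lift of an essential curve has even degree, so there is no Levy cycle. But a curve in $\Delta$ surrounding $w$ and $w'$ has two lifts of degree two homotopic to itself. It is an obstruction, so $f$ has no realization. ∎
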